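# Subspaces of quotients of C(K) for countable compact K

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every Banach space with separable dual is isometric to a subspace of a quotient of $C(K)$ for some countable compact $K$. In particular, a quotient of $C(\omega^\omega)$ contains $\ell_2$. This answers negatively the question of Odell and Rosenthal whether such quotients are $c_0$-saturated. We also determine, up to isomorphism, all subspaces of quotients of $C(\omega^{\omega^\alpha})$: they are the spaces with separable dual that satisfy subsequential upper tree estimates with respect to the Schreier space $X_\alpha$.

## 1. Introduction

Banach spaces are real and subspaces are closed. For an ordinal $\gamma$ we write $C(\gamma)=C([1,\gamma])$. A *subquotient* of $W$ is a space $X/N$ with $N\subset X\subset W$. It is both a quotient of a subspace and a subspace of a quotient. A space is *$c_0$-saturated* if each of its infinite-dimensional subspaces contains an isomorphic copy of $c_0$.

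Pełczyński and Semadeni [PS] proved that $C(K)$ is $c_0$-saturated for countable compact $K$. The following question was already described as well known by Odell [O, Problem 4]. It is also posed by Rosenthal [R] and recorded as open by Gasparis [G2].

> Is every quotient of $C(\omega^\omega)$, or more generally of $C(K)$ with $K$ countable compact, $c_0$-saturated?

Rosenthal also asked the same question for quotients of isometric $\ell_1$-preduals; see [G1].

### Previous results

To my knowledge, the best previous results are the following.

- Quotients of $c_0$ embed in $c_0$ (Johnson and Zippin [JZ]). So the answer is positive when $C(K)$ is isomorphic to $c_0$.
- Some quotient of $C(\omega^\omega)$ embeds in no $C(K)$ with $K$ countable (Alspach [A]). That quotient is still $c_0$-saturated.
- Every quotient of the Schreier space $X_1$, a particular subspace of $C(\omega^\omega)$, is $c_0$-saturated (Odell [O]).
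- Every space with a shrinking unconditional basis satisfying an upper $p$-estimate, $p>1$, is a quotient of an isomorphically polyhedral space (Gasparis [G1, G2]). The spaces constructed for $\ell_p$ in [G1] embed in no $C(K)$ with $K$ countable.
- Every separable reflexive space is a quotient of some $c_0$-saturated space (Argyros and Raikoftsalis [AR]).

### New results

Let $Sz$ denote the Szlenk index.

**Theorem A.** *Let $1\le\alpha<\omega_1$. Every separable Banach space $Y$ with $Sz(Y)\le\omega^\alpha$ is isometric to a subquotient of $C(\omega^{\omega^\alpha})$.*

Since $Sz(\ell_2)=\omega$, a quotient of $C(\omega^\omega)$ contains $\ell_2$ isometrically. Both questions above therefore have negative answers. The second theorem identifies exactly which spaces occur.

**Theorem B.** *Let $1\le\alpha<\omega_1$. For an infinite-dimensional Banach space $Y$ the following are equivalent.*

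1. *$Y$ is isomorphic to a subquotient of $C(\omega^{\omega^\alpha})$.*
2. *$Y^*$ is separable and $Y$ satisfies subsequential $X_\alpha$-upper tree estimates.*
3. *$Y$ embeds in a space with a shrinking finite-dimensional decomposition (FDD) satisfying subsequential $X_\alpha$-upper block estimates.*

The equivalence of (2) and (3) is due to Causey [C]. Their equivalence with (1) is new. The analogue for $\alpha=0$ is the known description of the subquotients of $c_0$ [JZ, K].

**Corollary C.**

(a) *A Banach space has separable dual if and only if it is isometric to a subquotient of $C(K)$ for some countable compact $K$.*

(b) *For infinite countable compact $K$, all quotients of $C(K)$ are $c_0$-saturated if and only if $C(K)$ is isomorphic to $c_0$.*

(c) *For $1\le\alpha<\omega_1$, a single quotient of $C(\omega^{\omega^\alpha})$ contains isomorphic copies of all its subquotients. In particular, one quotient of $C(\omega^\omega)$ contains isomorphic copies of all separable superreflexive spaces.*

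### Method

We adapt the central idea of Causey's proof of [C, Theorem 5.5]. There a functional is split into geometric scales, and the bound on the Szlenk index places each scale in a compact family of rank below $\omega^\alpha$. All the scales are then absorbed into one family of rank $\omega^\alpha$ and summed.

Causey uses this to obtain a norm inequality. We use it to represent every functional exactly by a measure on one countable space. The vectors are represented by functions in a nonlinear way, which is why the result is a subquotient rather than a subspace.

## 2. Preliminaries

For a compact metrizable space $K$, let $K^{(\xi)}$ be its $\xi$-th Cantor–Bendixson derived set.

Let $D$ be a weak\* compact subset of a dual space, with the norm metric, or a compact subset of the product $[-1,1]^{\mathbb N}$, with the supremum metric. Let $s_\varepsilon(D)$ be the set of points of $D$ all of whose relative (weak\* or product) neighbourhoods have diameter greater than $\varepsilon$. The iterates $s_\varepsilon^\xi(D)$, with intersections at limit ordinals, are compact and increase with $D$. By definition, $Sz(Y)\le\xi$ when $s^\xi_\varepsilon(B_{Y^*})=\varnothing$ for every $\varepsilon>0$.

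We use the following known facts.

**(F1)** A separable space has countable Szlenk index if and only if its dual is separable. Superreflexive spaces have index at most $\omega$. See [L].

**(F2)** Every nonempty countable compact space $K$ is homeomorphic to an ordinal interval $[1,\gamma]$. If $K^{(\xi)}$ is a singleton, one can take $\gamma=\omega^\xi$ [MS].

**(F3)** If $\beta<\omega_1$ and $\omega^{\omega^\beta}\le\gamma<\omega^{\omega^{\beta+1}}$, then $C(\gamma)$ is isomorphic to $C(\omega^{\omega^\beta})$ [BP] and has Szlenk index $\omega^{\beta+1}$ [S].

**(F4)** The Schreier family $\mathcal S_\alpha$ [AA] is a family of finite subsets of $\mathbb N$ that contains all singletons and is compact in $2^{\mathbb N}$. It is *hereditary* (closed under subsets). It is also *spreading*: if $\{m_1<\dots<m_r\}\in\mathcal S_\alpha$ and $m_i\le n_i$, then $\{n_1<\dots<n_r\}\in\mathcal S_\alpha$. Finally, $\mathcal S_\alpha^{(\omega^\alpha)}=\{\varnothing\}$.

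The Schreier space $X_\alpha$, with unit vector basis $(e_n)$, is the completion of $c_{00}$ under
$$\|x\|_\alpha=\sup_{F\in\mathcal S_\alpha}\sum_{n\in F}|x(n)|.$$

An FDD satisfies *subsequential $X_\alpha$-upper block estimates* if there is $C$ such that
$$\Big\|\sum a_iz_i\Big\|\le C\Big\|\sum a_ie_{\min\operatorname{supp}z_i}\Big\|_\alpha \tag{2.1}$$
for all normalized block sequences $(z_i)$ and all $(a_i)\in c_{00}$.

A space satisfies *subsequential $X_\alpha$-upper tree estimates* if there is $C$ with the following property. Let $(y_{(k_1,\dots,k_{2n})})$ be unit vectors, indexed by increasing sequences of even length and weakly null in the last index. Then there are $k_1<k_2<\cdots$ such that $(y_{(k_1,\dots,k_{2n})})_n$ is $C$-dominated by $(e_{k_{2n-1}})_n$.

Let $\mathcal Z_\alpha$ be the class of spaces with a shrinking FDD satisfying (2.1) for some $C$. The next statement is [C, Theorems 5.1 and 5.4] applied to $X_\alpha$, as in [C, Corollary 5.6]. It extends work of Freeman, Odell, Schlumprecht and Zsák [FOSZ], and is not needed for Theorem A.

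**(F5)** For an infinite-dimensional $Y$ with separable dual, the following are equivalent: $Y$ satisfies subsequential $X_\alpha$-upper tree estimates; $Y$ is a quotient of a member of $\mathcal Z_\alpha$; $Y$ embeds in a member of $\mathcal Z_\alpha$. Moreover, one member of $\mathcal Z_\alpha$ contains isomorphic copies of all such $Y$.

From now on fix $1\le\alpha<\omega_1$. Call a compact metrizable space $K$ **small** if $K^{(\omega^\alpha)}=\varnothing$. Small spaces are countable.

**Lemma 1.** *Among compact metrizable spaces, smallness passes to closed subsets, finite unions, continuous images and finite products. A compact metrizable space admitting a continuous finite-to-one map into a small space is small.*

*Proof.* These follow from standard properties of derived sets. Derivation is monotone and commutes with finite unions of compact sets. For continuous $\varphi$ we have $\varphi(K)^{(\xi)}\subset\varphi(K^{(\xi)})$, with equality if $\varphi$ is finite-to-one. The rank of a point $(p,q)$ in a product is at most the natural sum of the ranks of $p$ and $q$, and the ordinals below $\omega^\alpha$ are closed under natural sums. ∎

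Both theorems rest on the following criterion.

**Lemma 2.** *Let $(y_i)$ be a dense sequence in $B_Y$, and let $B\subset B_{Y^*}$ be $1$-norming. Let $\Omega$ be a topological sum of countably many small spaces, and let $f_i\in C_0(\Omega)$ satisfy $\|f_i\|\le1$. Suppose that for every $y^*\in B$ there is a measure $\mu$ on $\Omega$ with $\|\mu\|\le\lambda$ and*
$$\int f_i\,d\mu=y^*(y_i)\qquad(i\in\mathbb N).$$
*Then $Y$ is $\lambda$-isomorphic to a subquotient of $C(\omega^{\omega^\alpha})$, and isometric to one if $\lambda=1$.*

*Proof.* The hypothesis gives $\|\sum a_iy_i\|\le\lambda\|\sum a_if_i\|$ for all $(a_i)\in c_{00}$. So $Qf_i=y_i$ defines an operator of norm at most $\lambda$ from $X=\overline{\operatorname{span}}(f_i)$ to $Y$.

The closure of $Q(B_X)$ contains $B_Y$. By successive approximation, the image of the open unit ball of $X$ contains the open unit ball of $Y$. The induced map $X/\ker Q\to Y$ is therefore bijective, has norm at most $\lambda$, and has inverse of norm at most $1$.

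Let $K$ be the one-point compactification of $\Omega\sqcup[1,\omega^{\omega^\alpha})$. It is countable, and $K^{(\omega^\alpha)}=\{\infty\}$. By (F2), $C(K)$ is isometric to $C(\omega^{\omega^\alpha})$. Extension by zero embeds $X$ isometrically in $C(K)$. ∎

## 3. Proof of Theorem A

We first treat a single scale. The next lemma is a variant of an approximation lemma of Zippin [Z].

**Lemma 3.** *Let $G$ be a finite $\varepsilon/2$-net in $[-1,1]$. Let $D\subset[-1,1]^{\mathbb N}$ be compact with $s_\varepsilon^\xi(D)=\varnothing$. Then there is a compact $A\subset G^{\mathbb N}$ with $A^{(\xi)}=\varnothing$ such that every $x\in D$ satisfies $\|x-a\|_\infty\le2\varepsilon$ for some $a\in A$.*

*Proof.* We use induction on $\xi$. The case $\xi=0$ is trivial. At a limit ordinal, compactness shows that an earlier derived set of $D$ is already empty.

Suppose the lemma holds for $\xi$, and $s_\varepsilon^{\xi+1}(D)=\varnothing$. Each point of $D$ has a closed neighbourhood $U$ in $D$ with $\operatorname{diam}(U\cap s_\varepsilon^\xi(D))\le\varepsilon$. Finitely many such $U$ cover $D$, and $s^\xi_\varepsilon(U)\subset U\cap s^\xi_\varepsilon(D)$. Treating each $U$ separately and taking the union, we may assume that $\operatorname{diam}s_\varepsilon^\xi(D)\le\varepsilon$.

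Choose $a\in G^{\mathbb N}$ with $\|x-a\|_\infty\le3\varepsilon/2$ for all $x\in s_\varepsilon^\xi(D)$. The compact sets
$$D_n=\{x\in D:|x(n)-a(n)|\ge2\varepsilon\}$$
miss $s_\varepsilon^\xi(D)$, so $s_\varepsilon^\xi(D_n)=\varnothing$. Let $A_n$ be given by the induction hypothesis for $D_n$. Obtain $A_n'$ from $A_n$ by replacing the first $n-1$ coordinates of each element with those of $a$. As a continuous image of $A_n$, the set $A_n'$ is compact with empty $\xi$-th derived set. Put
$$A=\{a\}\cup\bigcup_nA_n'.$$

Every neighbourhood of $a$ contains all but finitely many $A_n'$. Hence $A$ is compact, and each point other than $a$ has a neighbourhood meeting only finitely many $A_n'$. It follows that $A^{(\xi)}\subset\{a\}$ and $A^{(\xi+1)}=\varnothing$.

Let $x\in D$. If $x$ lies in no $D_n$, then $\|x-a\|_\infty\le2\varepsilon$. Otherwise take the least $n$ with $x\in D_n$, and $b\in A_n$ with $\|x-b\|_\infty\le2\varepsilon$. Since $|x(i)-a(i)|<2\varepsilon$ for $i<n$, the element of $A_n'$ obtained from $b$ is also within $2\varepsilon$ of $x$. ∎

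We combine the scales by a signed digit expansion, similar to the iteration in the proof of Tietze's extension theorem.

*Proof of Theorem A.* We may assume $Y\ne\{0\}$. Choose $(y_n)$ dense in $B_Y$ with $0<\|y_n\|<1$. Define
$$R:B_{Y^*}\to[-1,1]^{\mathbb N},\qquad Ry^*=\big(y^*(y_n)/\|y_n\|\big)_n.$$
This map is an isometry, and a weak\*-to-product homeomorphism onto its range $D$. Thus $s_\varepsilon^{\omega^\alpha}(D)=\varnothing$ for all $\varepsilon>0$.

Put $\eta_j=\frac13(\frac23)^{j-1}$ for $j\ge1$. By Lemma 3 there are finite sets $G_j$ and small sets $A_j\subset G_j^{\mathbb N}$ such that each point of $D$ is within $\eta_j$ of a point of $A_j$. By Lemma 1, $L_j=A_1\times\dots\times A_j$ is small. Let $\Omega=\bigsqcup_jL_j$.

Since $\|y_n\|<1$, we can choose $\theta_n\in[\frac23,\frac34)$ with $4(1-\theta_n)\|y_n\|\le1$. For $(b_1,\dots,b_j)\in L_j$ define signs recursively by
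$$\sigma_i(n)=\operatorname{sign}\Big(b_i(n)-\sum_{l<i}(1-\theta_n)\theta_n^{\,l-1}\sigma_l(n)\Big)\qquad(1\le i\le j),$$
where $\operatorname{sign}0=1$. The sign $\sigma_j(n)$ depends only on $b_1(n),\dots,b_j(n)$, which range over finite sets. It is therefore continuous on $L_j$. Define $f_n$ on $\Omega$ by
$$f_n=4(1-\theta_n)\|y_n\|\,(4\theta_n/3)^{j-1}\sigma_j(n)\quad\text{on }L_j.$$
Then $\|f_n\|\le1$. Also $f_n\in C_0(\Omega)$, because $4\theta_n/3<1$.

Fix $y^*\in B_{Y^*}$, put $x=Ry^*$, and choose $b_j\in A_j$ with $\|x-b_j\|_\infty\le\eta_j$ for every $j$. Fix $n$, write $\theta=\theta_n$, and set
$$r_j=x(n)-\sum_{l\le j}(1-\theta)\theta^{l-1}\sigma_l(n).$$

We claim that $|r_j|\le\theta^j$. This holds for $j=0$. Suppose it holds for $j-1$ and that $\sigma_j(n)=1$. Then
$$-(2\theta-1)\theta^{j-1}\le-\eta_j\le r_{j-1}\le\theta^{j-1}.$$
Subtracting $(1-\theta)\theta^{j-1}$ gives $-\theta^j\le r_j\le\theta^j$. The case $\sigma_j(n)=-1$ is symmetric, so the claim follows.

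Consider the probability measure
$$\mu=\sum_{j\ge1}\tfrac14\big(\tfrac34\big)^{j-1}\delta_{(b_1,\dots,b_j)}$$
on $\Omega$. Since $r_j\to0$, for every $n$ we have
$$\int f_n\,d\mu=\|y_n\|\sum_{j\ge1}(1-\theta_n)\theta_n^{\,j-1}\sigma_j(n)=\|y_n\|\,x(n)=y^*(y_n).$$
Lemma 2 applies with $\lambda=1$. ∎

## 4. Proof of Theorem B

Conditions (2) and (3) are equivalent by (F5).

### 4.1. Proof that (1) implies (3)

By (F2) and (F4), $C(\omega^{\omega^\alpha})$ is isometric to $C(\mathcal S_\alpha)$. By (F5), it suffices to show that $C(\mathcal S_\alpha)\in\mathcal Z_\alpha$.

For $n\ge1$ put $(P_nf)(F)=f(F\cap[1,n])$. These are finite-rank projections with $P_nP_m=P_{\min(m,n)}$, and $P_nf\to f$ by uniform continuity. They are thus the partial sum projections of an FDD.

Let $(f_i)$ be a normalized block sequence, and let $m_i$ and $n_i$ be the least and greatest elements of $\operatorname{supp}f_i$. For $i\ge2$ we have $f_i=(P_{n_i}-P_{m_i-1})f_i$, so $f_i(F)=0$ unless $F$ meets $[m_i,n_i]$. In particular $(f_i)$ is pointwise null, hence weakly null. So the FDD is shrinking.

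Fix $F\in\mathcal S_\alpha$. Let $i_1<\dots<i_r$ be the indices $i$ for which $F$ meets $[m_i,n_i]$, and pick $p_l\in F\cap[m_{i_l},n_{i_l}]$. Since $p_{l-1}<m_{i_l}$, heredity and spreading give $\{m_{i_2},\dots,m_{i_r}\}\in\mathcal S_\alpha$. Therefore
$$\Big|\sum_ia_if_i(F)\Big|\le2\max_i|a_i|+\sum_{l=2}^r|a_{i_l}|\le3\Big\|\sum_ia_ie_{m_i}\Big\|_\alpha .$$
This is (2.1). ∎

### 4.2. Auxiliary families

Under (3) the Szlenk index may be $\omega^{\alpha+1}$, so a whole scale need not fit in a small space. We will cut each scale into pieces that do fit. The following families measure the size of a piece.

**Lemma 4.** *For each $k\ge1$ there is a small hereditary family $\mathcal H_k\subset2^{\mathbb N}$ of finite sets, containing all singletons, with the following property. For every finite $A\notin\mathcal H_k$ there is a probability vector $x$ supported on $A$ such that*
$$\sum_{n\in F}x(n)<2^{-k}\quad\text{whenever }F\in\mathcal S_\alpha\text{ meets }[1,k].$$

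*Proof.* Let
$$\mathcal K=\{F\in\mathcal S_\alpha:F\cap[1,k]\ne\varnothing\}\cup\{F\subset\mathbb N:|F|\le1\}.$$
The first set is closed in $\mathcal S_\alpha$ and omits $\varnothing$, so it is small by (F4). The second is a convergent sequence with its limit. Hence $\mathcal K$ is small, and $Sz(C(\mathcal K))\le\omega^\alpha$ by (F2) and (F3).

Define $\chi_n\in C(\mathcal K)$ by $\chi_n(F)=1_F(n)$. Say that a probability measure $\mu$ on $\mathcal K$ *witnesses* $A\subset\mathbb N$ if $\mu(\chi_n)\ge2^{-k}$ for all $n\in A$. Let $\mathcal H_k$ be the family of sets having a witness.

This family is hereditary and contains the singletons. Its members are finite, because $\mu(\chi_n)\to0$ by dominated convergence. If $\mu_m$ witnesses $A_m$, $A_m\to A$, and $\mu_m\to\mu$ weak\*, then $\mu$ witnesses $A$. So $\mathcal H_k$ is compact.

Put $\varepsilon=2^{-k-1}$. We show by induction that every $A\in\mathcal H_k^{(\xi)}$ has a witness in $s_\varepsilon^\xi(B_{C(\mathcal K)^*})$. The case $\xi=0$ is clear. Limit stages follow because the witnesses of $A$ form a weak\* compact set.

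Let $A\in\mathcal H_k^{(\xi+1)}$. Choose $A_m\in\mathcal H_k^{(\xi)}\setminus\{A\}$ converging to $A$, with witnesses $\mu_m\in s_\varepsilon^\xi(B_{C(\mathcal K)^*})$. Passing to a subsequence, we may assume that $\mu_m\to\mu$ weak\*. Since $A$ is finite, we may also assume that there are $n_m\in A_m\setminus A$ with $n_m\to\infty$. Then $\mu$ witnesses $A$, and
$$\liminf_m\|\mu_m-\mu\|\ge\liminf_m(\mu_m-\mu)(\chi_{n_m})\ge2^{-k}>\varepsilon.$$
So $\mu\in s_\varepsilon^{\xi+1}(B_{C(\mathcal K)^*})$, completing the induction. Taking $\xi=\omega^\alpha$ shows that $\mathcal H_k$ is small.

Finally, let $A\notin\mathcal H_k$ be finite. Then $\max_\mu\min_{n\in A}\mu(\chi_n)<2^{-k}$. Only the finitely many traces $F\cap A$, $F\in\mathcal K$, matter here. The finite minimax theorem therefore gives a probability vector $x$ on $A$ with $\max_{F\in\mathcal K}\sum_{n\in F}x(n)<2^{-k}$. ∎

### 4.3. Proof that (3) implies (1)

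Let $Z\in\mathcal Z_\alpha$. It suffices to show that $Z$ is isomorphic to a subquotient of $C(\omega^{\omega^\alpha})$. After renorming, we may assume that its FDD is bimonotone and satisfies (2.1) with constant $C$.

Let $P_n$ be the partial sum projections, with $P_0=0$. Put $B_n=B_{Z^*}\cap P_n^*Z^*$. Each $B_n$ is norm compact, and $B=\bigcup_nB_n$ is $1$-norming. For a sequence $g=(g(n))_{n\ge1}$ in $Z^*$, set $g(0)=0$ and define its *jump set* by
$$J(g)=\{n\ge1:g(n)\ne g(n-1)\}.$$

**Step 1: the space $\Omega$ and the functions $f_i$.**

For $j,n\ge0$ fix a finite $2^{-j}$-net $D_{j,n}\subset B_n$. Thus $D_{j,0}=\{0\}$. For $j,n\ge1$ put
$$V_{j,n}=6B_{Z^*}\cap\Big\{2^j(a-b):a\in\bigcup_{m\le n}D_{j,m},\ b\in\bigcup_{m\le n}D_{j-1,m}\Big\},\qquad W_n=\bigcup_{j=1}^nV_{j,n}.$$
These are finite sets containing $0$. For $k,j\ge1$ define
$$L_k=\Big\{g\in\prod_nW_n:\ g(n)=0\text{ for }n<k,\ \ J(g)\text{ is a union of }5k+7\text{ members of }\mathcal H_k\Big\},$$
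$$M_j=\Big\{h\in\prod_nV_{j,n}:\ h(n)=0\text{ for }n\ge j\Big\}.$$

Each $M_j$ is finite. The unions of $5k+7$ members of $\mathcal H_k$ form a continuous image of $\mathcal H_k^{5k+7}$, and hence a small family. The map $J:\prod_nW_n\to2^{\mathbb N}$ is continuous, so $L_k$ is compact. It is finite-to-one on $L_k$, since $g$ is determined by the finite set $J(g)$ and its values there. By Lemma 1, $L_k$ is small.

Let $\Omega$ be the topological sum of all the $L_k$ and all the $M_j$. Choose a dense sequence $(z_i)$ in $B_Z$ and integers $N_i\ge1$ with $P_{N_i}z_i=z_i$. Define
$$f_i(g)=\tfrac16\langle g(N_i),z_i\rangle\quad(g\in L_k),\qquad f_i(h)=\tfrac16\,2^{-j/2}\langle h(N_i),z_i\rangle\quad(h\in M_j).$$
Each $f_i$ is continuous and bounded by $1$. It vanishes on $L_k$ for $k>N_i$, and is bounded by $2^{-j/2}$ on $M_j$. So $f_i\in C_0(\Omega)$.

Now fix $z^*\in B$. It remains to construct the measure required by Lemma 2.

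**Step 2: splitting $z^*$ into scales.**

Put $u(n)=P_n^*z^*$ for $n\ge0$. This sequence is eventually constant. For each $j\ge0$, start from $p_0=0$ and let $p_{l+1}$ be the least $n>p_l$ with $\|u(n)-u(p_l)\|>2^{-j}$, as long as there is one. Let $T_j=\{p_1,p_2,\dots\}$, a finite set. Note that $T_0=\varnothing$.

For each $p\in T_j\cup\{0\}$ choose a point of $D_{j,p}$ within $2^{-j}$ of $u(p)$. Let $u_j(n)$ be the point chosen for the largest such $p\le n$. Then $u_0=0$, $J(u_j)\subset T_j$, and $\|u(n)-u_j(n)\|\le2^{1-j}$.

For $j\ge1$ put $v_j=2^j(u_j-u_{j-1})$. Then $\|v_j(n)\|\le6$, and
$$v_j(n)\in V_{j,n},\qquad J(v_j)\subset T_j\cup T_{j-1},\qquad u(n)=\sum_{j\ge1}2^{-j}v_j(n). \tag{4.1}$$

**Step 3: a summability estimate.**

Call a triple $(k,n,j)$, with $1\le k<n$ and $j\ge0$, *bad* if $T_j\cap(k,n]$ is nonempty and deleting its least element leaves a set outside $\mathcal H_k$. A *chain* is a finite sequence of bad triples $(k_i,n_i,j_i)_{i=1}^r$ with $n_i\le k_{i+1}$ for $i<r$. We claim that every chain satisfies
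$$\sum_{i=1}^r2^{-j_i}\le2C. \tag{4.2}$$

Let $A_i$ be $T_{j_i}\cap(k_i,n_i]$ without its least element. Let $x_i$ be the probability vector on $A_i$ given by Lemma 4 for $k=k_i$, and put $x=\sum_ix_i$.

Suppose $F\in\mathcal S_\alpha$, and $A_i$ is the first of these sets that $F$ meets. Then $F$ meets $[1,k_l]$ for all $l>i$. Hence
$$\sum_{m\in F}x(m)\le1+\sum_{l>i}2^{-k_l}\le2,$$
and so $\|x\|_\alpha\le2$.

For $m\in A_i$, let $m^-$ be its predecessor in $T_{j_i}$. Then $m^->k_i$ and $\|u(m)-u(m^-)\|>2^{-j_i}$. By bimonotonicity there is a unit vector $w_m$ supported in $(m^-,m]$ with $z^*(w_m)>2^{-j_i}$. These intervals are pairwise disjoint as $m$ ranges over $\bigcup_iA_i$, so the $w_m$ form a block sequence. Since $\min\operatorname{supp}w_m\le m$, (2.1) and spreading give
$$\sum_i2^{-j_i}\le z^*\Big(\sum_mx(m)w_m\Big)\le C\|x\|_\alpha\le2C.$$
This proves (4.2).

**Step 4: a change of time.**

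We now reparametrize $\mathbb N$, much as one reparametrizes a path by its variation. For $n\ge1$ let $\Phi(n)$ be the supremum of $\sum_i2^{-j_i}$ over all chains with $n_r\le n$. The empty chain is allowed and contributes $0$.

The function $\Phi$ is nondecreasing, and $0\le\Phi\le2C$. If $(k,n,j)$ is bad, appending it to a chain shows that $\Phi(n)\ge\Phi(k)+2^{-j}$. Put
$$t_n=2\Phi(n)+1-2^{-n},\qquad t_\infty=\lim_nt_n\le4C+1.$$
For $n>k$ we have $t_n-t_k\ge2^{-k-1}$. If $(k,n,j)$ is bad, then $t_n-t_k>2^{1-j}$. Since $\mathcal H_k$ contains the singletons, it follows that for $n>k$,
$$t_n-t_k\le2^{1-j}\ \Longrightarrow\ T_j\cap(k,n]\text{ is a union of two members of }\mathcal H_k. \tag{4.3}$$

**Step 5: cutting the scales into pieces.**

For $\tau\in[-1,t_\infty)$ define $g_\tau\in\prod_nW_n$ by
$$g_\tau(n)=\begin{cases}v_j(n)&\text{if }2^{-j}<t_n-\tau\le2^{1-j}\text{ for some }1\le j\le n,\\0&\text{otherwise.}\end{cases}$$
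For fixed $j\le n$, the first case occurs on a subinterval of $[-1,t_\infty)$ of length $2^{-j}$. Therefore
$$\int_{-1}^{t_\infty}g_\tau(n)\,d\tau=\sum_{j=1}^n2^{-j}v_j(n). \tag{4.4}$$

Let $k=k(\tau)$ be the least $n\ge1$ with $t_n>\tau$. We claim that $g_\tau\in L_k$.

Certainly $g_\tau(n)=0$ for $n<k$. For $n>k$ we have $t_n-\tau>t_n-t_k\ge2^{-k-1}$. So the integers greater than $k$ are partitioned into the following intervals, some of which may be empty:
$$I_0=\{n>k:t_n-\tau>1\},\qquad I_j=\{n>k:2^{-j}<t_n-\tau\le2^{1-j}\}\quad(1\le j\le k+1).$$
On $I_0$ we have $g_\tau=0$. On $I_j$ with $j\ge1$ we have $g_\tau=v_j$, because $j\le k+1\le n$ there. By (4.1), $J(g_\tau)$ is covered by:

- the point $k$ and the least elements of the nonempty $I_j$, which make at most $k+3$ singletons;
- the $2(k+1)$ sets $T_l\cap I_j$, where $1\le j\le k+1$ and $l\in\{j-1,j\}$.

Suppose such a set $T_l\cap I_j$ is nonempty, with greatest element $n$. Then
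$$t_n-t_k<t_n-\tau\le2^{1-j}\le2^{1-l}.$$
By (4.3), $T_l\cap I_j$ is covered by two members of $\mathcal H_k$. Altogether $J(g_\tau)$ is covered by $(k+3)+4(k+1)=5k+7$ members of $\mathcal H_k$. As $\mathcal H_k$ is hereditary, the claim follows.

**Step 6: the measure.**

The map $\tau\mapsto g_\tau\in L_{k(\tau)}\subset\Omega$ is Borel, since $k(\tau)$ and each coordinate $g_\tau(n)$ are Borel functions of $\tau$. Let $\nu$ be the image of Lebesgue measure on $[-1,t_\infty)$ under this map.

Define $h_j\in M_j$ by $h_j(n)=v_j(n)$ for $n<j$, and $h_j(n)=0$ otherwise. Put
$$\mu=6\nu+6\sum_{j\ge1}2^{-j/2}\delta_{h_j}.$$
Then $\|\mu\|\le6(4C+5)$, a bound independent of $z^*$. By (4.4) and (4.1),
$$\int f_i\,d\mu=\sum_{j\le N_i}2^{-j}\langle v_j(N_i),z_i\rangle+\sum_{j>N_i}2^{-j}\langle v_j(N_i),z_i\rangle=\langle u(N_i),z_i\rangle=z^*(z_i).$$
By Lemma 2, $Z$ is isomorphic to a subquotient of $C(\omega^{\omega^\alpha})$. This completes the proof of Theorem B. ∎

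## 5. Proof of Corollary C

(a) If $Y^*$ is separable, apply (F1) and Theorem A. Conversely, $C(K)^*=\ell_1(K)$ is separable for countable $K$, and having separable dual passes to subquotients.

(b) By (F2), we may take $K=[1,\gamma]$. If $\gamma<\omega^\omega$, then $C(K)$ is isomorphic to $c_0$ by (F3), and its quotients are $c_0$-saturated by [JZ]. If $\gamma\ge\omega^\omega$, then $C(K)$ is not isomorphic to $c_0$, and restriction maps it onto $C(\omega^\omega)$. By Theorem A, it has a quotient containing $\ell_2$.

(c) By Theorem B, the universal space of (F5) embeds in a quotient of $C(\omega^{\omega^\alpha})$. By Theorem B again, it contains isomorphic copies of all subquotients of $C(\omega^{\omega^\alpha})$. The last assertion follows from (F1) and Theorem A with $\alpha=1$. ∎
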